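# Ergodic Isaacs equations with a hypoelliptic controlled diffusion and application to the large time behaviour of viscosity solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an interior Hölder estimate for fully nonlinear equations built on Hörmander vector fields with drift. The nonlinearity need not be convex, and both the ellipticity ratio and the number of brackets are arbitrary. We use it to solve the ergodic Isaacs equation in the whole space, for a degenerate, multiplicative and controlled diffusion, under a controllability condition and a Lyapunov condition. The solution of the Cauchy problem, minus a linear function of time, converges to the ergodic solution at an algebraic rate. The rate is exponential when the nonlinearity is continuously differentiable in the Hessian. The results apply to stochastic differential games, for instance to Langevin dynamics with controlled temperature.

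## 1. Introduction

We study the ergodic equation
$$X_0v+F(x,\nabla v,\nabla^2v)=\lambda\quad\text{in }\mathbb R^n,\tag{1}$$
whose unknowns are a function $v$ and a real number $\lambda$, together with the Cauchy problem
$$\partial_tu=X_0u+F(x,\nabla u,\nabla^2u),\qquad u(0,\cdot)=g.\tag{2}$$
The data are:

- smooth vector fields $X_0,\dots,X_m$, which span the space only after taking brackets;
- the horizontal derivatives $\nabla u=(X_iu)_{1\le i\le m}$ and $\nabla^2u=\big(\frac12(X_iX_j+X_jX_i)u\big)_{1\le i,j\le m}$;
- an Isaacs nonlinearity, with positive definite $m\times m$ matrices $a_\iota$ indexed by pairs $\iota=(\iota_1,\iota_2)$:
$$F(x,p,M)=\inf_{\iota_1}\sup_{\iota_2}\big\{\operatorname{tr}(a_\iota(x)M)+b_\iota(x)\cdot p+f_\iota(x)\big\}.\tag{3}$$

When the diffusion is not controlled, (1) corresponds to the ergodic BSDEs of [FHT09, DHT11]. Hu, Madec and Richou [HMR15] proved that $u(t,x)-\lambda t-v(x)$ converges exponentially fast to a constant when the noise is additive and non-degenerate. Hu and Lemonnier [HL19] extended this to unbounded multiplicative noise. Their coupling argument needs an invertible and uncontrolled diffusion matrix.

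Known results for degenerate equations rely on other structure:

- [CFP16] treats Bellman equations under a contraction condition on the dynamics, and [GT20] treats dissipative equations with a concave driver.
- [CGMT15, LN14] obtain convergence on the torus, without a rate, from convexity or related conditions in the gradient.
- The hypoelliptic results of [AB10, MMT16] concern a linear second order operator.

For a controlled hypoelliptic diffusion, the obstacle is regularity. In the uniformly elliptic case, compactness comes from the Krylov–Safonov theorem or from the Ishii–Lions method; see [AL98]. For Hörmander operators in non-divergence form, estimates are known for linear equations with regular coefficients [BBLU10], under restrictions of Cordes–Landis type on the ellipticity ratio [GT11, AGT17, AT19], or with the help of a positive zeroth order term [FV20]. See also the open problems in [Sil22]. The linear theory does not apply to (3), even when $F$ does not depend on $x$, because the linearised coefficients are only measurable. We know of no earlier Hölder estimate for general $F$ with arbitrary ellipticity ratio, even for the Heisenberg or the kinetic vector fields.

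We prove the following.

1. Under Hörmander's condition alone, continuous viscosity solutions satisfy interior Hölder estimates of every exponent $\alpha<1$ for the control distance (Theorem 2).
2. If the system is also controllable and has a Lyapunov function $V$, then (1) has a solution, unique up to a constant added to $v$ (Theorem 11). Moreover (Theorem 12),
$$|u(t,x)-\lambda t-v(x)-L|\le CV(x)(1+t)^{-\vartheta}.$$
3. If $F$ is also of class $C^1$ in $M$, the rate is exponential (Theorem 13).

We do not obtain an estimate for arbitrary measurable coefficients, nor the exponential rate for every Lipschitz $F$.

The proof of Theorem 2 uses a blow-up argument, in the manner of [Sim97, Ser15], which reduces it to a Liouville theorem on a nilpotent group. The key observation is that increments in a central direction are bounded and are differences of two solutions. A sliding argument then removes the layers of the group one at a time. This combines the method of [BHM00] with a classical idea for harmonic functions on nilpotent groups [Mar66]. The passage to large times adapts the weighted norms of [HM11]. For the exponential rate, we find a ball on which $v$ is twice differentiable. The scheme is that of [Sav07, ASS12], but their measure estimates are not available here, and we replace them by the choice of an extremal test function.

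Section 2 fixes notations. Section 3 contains the local estimates. Section 4 solves the ergodic equation, and Section 5 establishes the rates. Applications are given in Section 6. Three lemmas on viscosity solutions are proved in the appendix.

## 2. Notations

Let $X_0,\dots,X_m$ be smooth vector fields on an open set $\Omega\subset\mathbb R^N$. We write $J\varphi=(X_0\varphi,\nabla\varphi,\nabla^2\varphi)$, and $c\cdot X=\sum_{i\ge1}c_iX_i$ for $c\in\mathbb R^m$. Euclidean derivatives are denoted by $D$.

The field $X_0$ has weight $2$ and the others have weight $1$. The weight $|I|$ of an iterated commutator $X_I$ is the sum of the weights of its entries. *Hörmander's condition* means that the $X_I$ span $\mathbb R^N$ at every point. On a compact set, those with $|I|\le s$ suffice, for some $s\ge2$.

The distance $d(x,y)$ is the infimum of the $r$ such that $x$ is joined to $y$ in unit time by a path with velocity $\sum_{|I|\le s}c_I(t)X_I$, where $|c_I|\le r^{|I|}$. Its balls are denoted by $B(x,r)$. Locally, $c|x-y|\le d(x,y)\le C|x-y|^{1/s}$.

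For $\nu\in(0,1]$ and $K\ge0$, set
$$P^+(M)=\sup_{\nu I\le a\le\nu^{-1}I}\operatorname{tr}(aM),\qquad P^-(M)=-P^+(-M),$$
$$\mathcal P^\pm[\varphi]=X_0\varphi+P^\pm(\nabla^2\varphi)\pm K|\nabla\varphi|.$$
A function $F_0$ is *$\nu$-elliptic* if $P^-(M'-M)\le F_0(M')-F_0(M)\le P^+(M'-M)$. We also set
$$E[\varphi]=X_0\varphi+F(x,\nabla\varphi,\nabla^2\varphi),$$
$$\mathcal M^+\varphi=X_0\varphi+\sup_\iota\{\operatorname{tr}(a_\iota\nabla^2\varphi)+b_\iota\cdot\nabla\varphi\},\qquad\mathcal M^-\varphi=-\mathcal M^+(-\varphi).$$

All inequalities are meant in the viscosity sense. Thus $E[u]\ge0$ means that $E[\varphi](x)\ge0$ whenever $\varphi$ is smooth and $u-\varphi$ has a local maximum at $x$. We refer to [CIL92] for the theorem of sums, half-relaxed limits and Perron's method.

## 3. The local equation

**Assumption 1.**

- (i) The fields $X_0,\dots,X_m$ satisfy Hörmander's condition.
- (ii) The function $F$ is finite and given by (3). On each compact set there are $\nu,K,\Lambda$ such that, for all $\iota$, we have $\nu I\le a_\iota\le\nu^{-1}I$ and $|b_\iota|\le K$, and $a_\iota,b_\iota,f_\iota$ are $\Lambda$-Lipschitz.

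Locally, $F$ is then $\nu$-elliptic in $M$ and $K$-Lipschitz in $p$, and
$$|F(x,p,M)-F(y,p,M)|\le C\Lambda|x-y|(1+|p|+|M|).\tag{4}$$

**Theorem 2 (Hölder estimate).** *Suppose Assumption 1 holds. Let $\Omega'\Subset\Omega$ be open, $\Gamma\subset\Omega'$ compact and $\alpha\in(0,1)$. Every bounded continuous solution of $E[u]=0$ in $\Omega'$ satisfies*
$$|u(x)-u(y)|\le C\Big(1+\sup_{\Omega'}|u|\Big)\,d(x,y)^\alpha,\qquad x,y\in\Gamma.$$
*The constant depends only on $\alpha,\Gamma,\Omega'$, the vector fields, $\nu,K,\Lambda$ and $\sup_{\Omega'}|F(\cdot,0,0)|$.*

The proof is completed in Section 3.3.

### 3.1. Lifting

Let $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$ be the free graded Lie algebra generated by $Y_0$, of weight $2$, and $Y_1,\dots,Y_m$, of weight $1$, truncated above weight $s$. Fix a basis $(Y_I)$ of commutators. We identify the corresponding group $G$ with $\mathfrak g$ by exponential coordinates, so that the identity is $0$ and $\xi^{-1}=-\xi$. The $Y_I$ are viewed as left invariant vector fields. Set $\delta_r\xi=(r^{|I|}\xi_I)_I$ and $\|\xi\|=\sum|\xi_I|^{1/|I|}$. Degrees of polynomials are counted with the weights.

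We use the lifting and approximation theorem of Rothschild and Stein [RS76, Theorems 4 and 5, and §18], together with [NSW85]. See [BB23] for a detailed account with drift. Near any point, one can add variables and find smooth fields $\widetilde X_i$, projecting onto the $X_i$, with the following properties.

- **(L1)** The commutators $\widetilde X_I$ corresponding to the $Y_I$ form a basis at each point. The map $\Theta_{x,r}(\xi)=\exp\big(\sum r^{|I|}\xi_I\widetilde X_I\big)(x)$ is a diffeomorphism on $\{\|\xi\|<c/r\}$, depending smoothly on $x$.
- **(L2)** As $r\to0$, the pull-back of $r^{|I|}\widetilde X_I$ by $\Theta_{x,r}$ converges to $Y_I$ in $C^\infty_{\rm loc}(G)$, uniformly in $x$.
- **(L3)** The lifted distance from $x$ to $\Theta_{x,r}(\xi)$ is comparable to $r\|\xi\|$.

By (L2) and the convergence of flows, if $x'=\Theta_{x,r}(\xi)$ then
$$\Theta_{x',r}^{-1}\big(\Theta_{x,r}(\zeta)\big)\longrightarrow\xi^{-1}\zeta\qquad(r\to0),\tag{5}$$
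uniformly in $x$ and locally uniformly in $\xi,\zeta$.

Paths can be lifted, so a small lifted ball projects onto the ball with the same radius. Viscosity inequalities can be lifted too (Lemma 19). When we work *in the lifted space*, we omit the tildes, and all balls lie in a fixed small neighbourhood where (L1)–(L3) hold.

### 3.2. A Liouville theorem

The next lemma is a version of Bony's maximum principle [Bon69]; see [BG19] for nonlinear operators. We include a proof that covers the drift.

**Lemma 3.** *Let $W$ be upper semicontinuous with $\mathcal P^+[W]\ge0$ in $\Omega$. The set $\Sigma$ where $W$ attains its maximum is forward invariant in $\Omega$ under the flows of $c\cdot X$ and $X_0+c\cdot X$, for every $c\in\mathbb R^m$.*

*Proof.* Call $(\varphi,x)$ a *test pair* if $x\in\Sigma$, $\varphi$ is smooth, and $\varphi|_\Sigma$ has a local minimum at $x$. A smooth field $\Xi$ leaves $\Sigma$ forward invariant if $\Xi\varphi(x)\ge0$ for all test pairs. Indeed, given a trajectory $y_t$, take $\varphi=|\cdot-y_t|^2$ and a point $x\in\Sigma$ nearest to $y_t$. This bounds the upper right derivative of $\operatorname{dist}(y_t,\Sigma)^2$ by $C\operatorname{dist}(y_t,\Sigma)^2$, and Gronwall's lemma applies.

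The subsolutions $(1+j(W-\max W))_+$ decrease to $\mathbf 1_\Sigma$, which is therefore a subsolution. Hence $\mathcal P^+[\varphi](x)\ge0$ for every test pair. Replace $\varphi$ by $\varphi-j(\varphi-\varphi(x))^2$ and let $j\to\infty$. This gives $\nabla\varphi(x)=0$. So $\Sigma$ is invariant under the fields $c\cdot X$.

It follows that $c\mapsto\varphi(e^{c\cdot X}x)$ has a local minimum at $0$. For $\varepsilon>0$, the implicit function theorem shows that
$$\widehat\varphi(y)=\min_{c\text{ near }0}\{\varphi(e^{c\cdot X}y)+\varepsilon|c|^2\}$$
is smooth near $x$, with the same value and differential at $x$ as $\varphi$. By invariance, $(\widehat\varphi,x)$ is a test pair. Also $\widehat\varphi(e^{c\cdot X}x)\le\varphi(x)+\varepsilon|c|^2$, so $\nabla^2\widehat\varphi(x)\le2\varepsilon I$. Therefore
$$0\le\mathcal P^+[\widehat\varphi](x)\le X_0\varphi(x)+C\varepsilon.$$
Thus $X_0\varphi(x)\ge0$, which completes the proof. ∎

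Let $\mathcal A\subset G$ be the set reached from $0$ by finitely many forward flows of the fields $c\cdot Y$ and $Y_0+c\cdot Y$. It is invariant under dilations. It has nonempty interior, because these fields generate $\mathfrak g$ [Kre74].

**Theorem 4 (Liouville theorem).** *Let $F_0$ be $\nu$-elliptic and $\alpha\in(0,1)$. Suppose that*
$$Y_0U+F_0(\nabla_Y^2U)=0\ \text{ on }G,\qquad|U(\xi)-U(\zeta)|\le C\|\xi^{-1}\zeta\|^\alpha.$$
*Then $U$ is constant.*

*Proof.* Let $\mathcal S$ be the class of all such functions, with $F_0$ and $C$ fixed. It is stable under left translations, addition of constants and locally uniform limits. Since
$$F_0(M)=\inf_{M'}\sup_{\nu I\le a\le\nu^{-1}I}\{\operatorname{tr}(a(M-M'))+F_0(M')\},$$
Lemma 17 shows that a difference $W$ of two elements of $\mathcal S$ satisfies $\mathcal P^+[W]\ge0$.

Let $G_k=\mathfrak g_k\oplus\dots\oplus\mathfrak g_s$. We show by downward induction on $k$ that $U(\xi z)=U(\xi)$ for all $U\in\mathcal S$ and $z\in G_k$. This is trivial for $k=s+1$, and the case $k=1$ is the theorem.

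Suppose it holds for $k+1$, and let $z\in G_k$. Since $z\xi\in\xi zG_{k+1}$, every $U\in\mathcal S$ satisfies
$$U(\xi z)-U(\xi)=U(z\xi)-U(\xi).$$
The left side is bounded in $\xi$. The right side is a difference of two elements of $\mathcal S$.

Suppose that the supremum $h$ of this function is positive, and take a maximising sequence $\xi_j$. Along a subsequence, $U(\xi_j\,\cdot)-U(\xi_j)$ converges to some $U_\infty\in\mathcal S$. The function $U_\infty(\xi z)-U_\infty(\xi)$ is at most $h$ and equals $h$ at $\xi=0$. By Lemma 3, it equals $h$ on $\mathcal A$.

Dilating an interior point, we see that $\mathcal A$ contains left translates of arbitrarily large balls. So for every integer $j$ there is $\zeta$ with $\zeta,\zeta z,\dots,\zeta z^j\in\mathcal A$. Then
$$jh=U_\infty(\zeta z^j)-U_\infty(\zeta)\le C\|z^j\|^\alpha\le Cj^\alpha\|z\|^\alpha,$$
which is impossible for large $j$. Hence $U(\xi z)\le U(\xi)$. The same argument with $z^{-1}$ gives equality. ∎

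### 3.3. The Hölder estimate

**Proposition 5.** *We work in the lifted space. Given $\alpha\in(0,1)$, $\nu$ and $K$, there are $\varepsilon_0,C>0$ with the following property. Let $F_0$ be $\nu$-elliptic with $F_0(0)=0$, and let $k\ge0$. Suppose that $u$ is bounded and locally $\alpha$-Hölder for $d$ in $B(x,r)$, and satisfies there*
$$|X_0u+F_0(\nabla^2u)|\le\varepsilon_0|\nabla^2u|+K|\nabla u|+k.\tag{6}$$
*Then, for $y,y'\in B(x,r/2)$,*
$$|u(y)-u(y')|\le C\Big(\frac{d(y,y')}r\Big)^\alpha\Big(\sup_{B(x,r)}|u|+kr^2\Big).$$

Here (6) stands for the corresponding pair of sub- and supersolution inequalities.

*Proof.* Decreasing $r$ slightly, we may assume that $u$ is $\alpha$-Hölder on the whole ball. Let $\rho(y)=r-d(x,y)$ and
$$H=\sup\Big\{\rho(y)^\alpha\frac{|u(y)-u(y')|}{d(y,y')^\alpha}:\ 0<d(y,y')\le\tfrac12\rho(y)\Big\}<\infty.$$
It suffices to show that $H\le C(\sup|u|+kr^2)$.

If this fails, then for each $j$ there is an example $u_j$ with $\varepsilon_0=1/j$ and $H_j>j(\sup|u_j|+kr^2)$. All the data $x,r,k,F_0$ may depend on $j$. Choose $y_j,y_j'$ realising half of $H_j$, and set
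$$r_j=d(y_j,y_j'),\qquad A_j=H_j\big(r_j/\rho(y_j)\big)^\alpha.$$
Then $A_j\le4\sup|u_j|$. Consequently $r_j/\rho(y_j)\to0$. Also $kr_j^2/A_j\le1/j$. Define
$$U_j(\xi)=A_j^{-1}\big(u_j(\Theta_{y_j,r_j}(\xi))-u_j(y_j)\big).$$
The domains of the $U_j$ exhaust $G$. By (L3) and (5), locally uniformly,
$$|U_j(\xi)-U_j(\zeta)|\le C\big(\|\xi^{-1}\zeta\|+o(1)\big)^\alpha.$$
So a subsequence converges locally uniformly to a function $U$ with the Hölder bound of Theorem 4. It is not constant, because $U_j(0)=0$ and $|U_j|\ge1/2$ at the points $\Theta_{y_j,r_j}^{-1}(y_j')$, which form a bounded sequence.

The functions $M\mapsto r_j^2A_j^{-1}F_0(A_jr_j^{-2}M)$ are $\nu$-elliptic and vanish at $0$. Along a subsequence they converge locally uniformly to a $\nu$-elliptic function $F_\infty$. After rescaling, the right side of (6) is at most $j^{-1}|\nabla^2U_j|+Kr_j|\nabla U_j|+j^{-1}$. By (L2) and stability, $Y_0U+F_\infty(\nabla_Y^2U)=0$. This contradicts Theorem 4. ∎

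*Proof of Theorem 2.* Fix $x_0\in\Gamma$. By Lemma 18, on a fixed neighbourhood of $x_0$, $u$ is a uniform limit of Lipschitz functions $w$ with $|E[w]|\le1$. Lift these inequalities, and set $F_0(M)=F(x_0,0,M)-F(x_0,0,0)$.

By (4), each $w$ satisfies (6) on a ball about the lift of $x_0$. The radius of the ball and the constant $k$ depend only on the data listed in the theorem. Proposition 5 gives an estimate which does not involve the Lipschitz constant of $w$. We pass to the limit, project, and cover $\Gamma$ by finitely many balls. ∎

### 3.4. Supersolutions on small balls

**Lemma 6.** *We work in the lifted space. There are a compact set $Q\subset G$ with nonempty interior and constants $C,\gamma,r_0>0$ with the following property. Let $r\le r_0$ and $k\ge0$. Let $Z\ge0$ be continuous, with $\mathcal P^-[Z]\le k$ in $B(x,Cr)$. Then, for $y\in\Theta_{x,r}(Q)$ and $\rho\in(0,1]$,*
$$\inf_{B(y,\rho r)}Z\le C\rho^{-\gamma}\big(Z(x)+kr^2\big).$$

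*Proof.*

**Step 1: one scale.** Let $Q_1\subset\mathcal A$ be compact and $\tau>0$. We claim that there is $C_1$ such that the following holds for small $r$. If $Z\ge0$ and $\mathcal P^-[Z]\le k$ in $B(x,C_1r)$, then for each $\xi\in Q_1$,
$$\min_{\|\xi'\|\le\tau}Z\big(\Theta_{x,r}(\xi\xi')\big)\le C_1\big(Z(x)+kr^2\big).\tag{7}$$

Otherwise, take counterexamples with $C_1=j$, $r\le j^{-2}$ and $\xi_j\to\xi\in Q_1$. Normalise them so that the left side of (7) equals $1$. The lower half-relaxed limit of $\min(1,Z\circ\Theta_{x,r})$ is a nonnegative supersolution of $Y_0Z+P^-(\nabla^2_YZ)\le0$ on $G$. It vanishes at $0$ and equals $1$ at $\xi\in\mathcal A$. This contradicts Lemma 3, applied to its negative.

**Step 2: iteration.** Take $\xi_0\in\operatorname{int}\mathcal A$ and a compact neighbourhood $Q\subset\operatorname{int}\mathcal A$ of $\xi_0$. Choose $\theta\in(0,1)$ so small that $Q_1=Q(\delta_\theta\xi_0)^{-1}\subset\mathcal A$. Then choose $\tau$ so small that $(\delta_{1/\theta}\xi')\xi_0\in\operatorname{int}Q$ whenever $\|\xi'\|\le\tau$.

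Let $y=\Theta_{x,r}(\zeta)$ with $\zeta\in Q$. Apply (7) with $\xi=\zeta(\delta_\theta\xi_0)^{-1}$, and let $x_1=\Theta_{x,r}(\xi\xi')$ be a minimum point. By (5),
$$\Theta_{x_1,\theta r}^{-1}(y)=(\delta_{1/\theta}\xi')^{-1}\xi_0+o(1),$$
which belongs to $Q$ if $r_0$ is small. So we can repeat the construction from $x_1$ at scale $\theta r$, and so on. We obtain points $x_j$ with
$$d(x_j,y)\le C\theta^jr,\qquad Z(x_j)\le(C_1+1)^j\big(Z(x)+kr^2\big).$$
All the balls used lie in $B(x,Cr)$. We conclude by taking the first $j$ with $C\theta^j<\rho$. ∎

## 4. The ergodic equation

From now on, the fields and $F$ are defined on $\mathbb R^n$.

**Assumption 7.** The function $F$ satisfies Assumption 1(ii), and:

- (i) the fields $X_0-\partial_t,X_1,\dots,X_m$ satisfy Hörmander's condition in $\mathbb R^{1+n}$;
- (ii) there is $T_0>0$ such that, from every initial point, the points reached at time $T_0$ by $\dot x=X_0+c(t)\cdot X$, with $c$ piecewise constant, are dense in $\mathbb R^n$;
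- (iii) there are $\kappa>0$, $C_0\ge1$ and a smooth function $V\ge1$, tending to infinity at infinity, such that
$$\mathcal M^+V\le\kappa(C_0-V),\qquad\sup_\iota\nabla V\cdot a_\iota\nabla V\le C_0V^2,\qquad|F(\cdot,0,0)|\le C_0V.$$

Section 3 applies to (2), with the drift $X_0-\partial_t$.

A *solution* of (2) is a continuous viscosity solution on $[0,\infty)\times\mathbb R^n$ such that $u/V$ is bounded on bounded time intervals. We call $w$ *extremal* if it has the same continuity and growth, and both $w$ and $-w$ are subsolutions of $\partial_tw\le\mathcal M^+w$. By Lemma 17, the difference of two solutions is extremal.

The function $V_t=C_0(1-e^{-\kappa t})+e^{-\kappa t}V$ satisfies $\partial_tV_t\ge\mathcal M^+V_t$. Also $\mathcal M^+(V^2)\le CV^2$. Penalising by $\varepsilon e^{C't}V^2$ with $C'>C$, we get the following for every upper semicontinuous subsolution of $\partial_tw\le\mathcal M^+w$ with growth at most $V$:
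$$w(0)\le A+BV\ \text{ with }B\ge0\quad\Longrightarrow\quad w(t)\le A+BV_t.\tag{8}$$

In particular, comparison holds for (2). Perron's method then gives a unique solution for each continuous $g$ with $g/V$ bounded. As barriers, one takes $\varphi\pm C(e^{C't}-1)V$, where $\varphi$ is smooth, lies above or below $g$, and is a multiple of $V$ outside a compact set.

### 4.1. A contraction estimate

Fix $x_0\in\mathbb R^n$. Let $\mathcal B_r$ be the Euclidean ball of $\mathbb R^{1+n}$ with centre $(1,x_0)$ and radius $r$.

**Lemma 8.** *Let $\Gamma\subset\mathbb R^n$ be compact. There are $T_1,\gamma,c,r_0>0$ with the following property. If $Z\ge0$ is continuous, $\partial_tZ\ge\mathcal M^-Z$ on $(0,\infty)\times\mathbb R^n$, and $Z\ge1$ on $\mathcal B_r$ with $r\le r_0$, then $Z(T_1,\cdot)\ge cr^\gamma$ on $\Gamma$.*

*Proof.* Let $y$ be a lift of $(1,x_0)$, and fix a small $R>0$. Each point $x$ of the open set $\Theta_{y,R}(-\operatorname{int}Q)$ satisfies $y\in\Theta_{x,R}(Q)$. Apply Lemma 6 at scale $R$, with $\rho$ a small multiple of $r$, and project. This gives $Z\ge c'r^\gamma$ on a fixed nonempty open set $O\subset(0,\infty)\times\mathbb R^n$.

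Pick $(t',x')\in O$ and set $T_1=t'+T_0$. It remains to show that nonnegative supersolutions with $Z\ge1$ on $O$ are uniformly positive on $\{T_1\}\times\Gamma$. If not, a lower half-relaxed limit of functions $\min(1,Z)$ is a nonnegative supersolution which equals $1$ on $O$ and vanishes at some $(T_1,x)$. By Lemma 3 and Assumption 7(ii), it vanishes on $\{t'\}\times\mathbb R^n$. This is a contradiction. ∎

For $\beta\in(0,1]$, define the seminorm
$$\|w\|_\beta=\inf_{c\in\mathbb R}\ \sup_x\frac{|w(x)-c|}{1+\beta V(x)}.$$

**Proposition 9.** *There are $T,\gamma,c_0,r_0>0$ with the following property. Let $r\le r_0$, $\beta=c_0r^\gamma$ and $A>0$. If $w$ is extremal, $\|w(0)\|_\beta\le A$ and $\operatorname{osc}_{\mathcal B_r}w\le A/2$, then*
$$\|w(T)\|_\beta\le(1-\beta)A.$$

*Proof.* We may assume that $A=1$ and $|w(0)|\le1+\beta V$. Changing the sign of $w$ if necessary, we may also assume that $w(1,x_0)\le0$.

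By (8), the function $Z=1+\beta V_t-w$ is nonnegative. It satisfies $\partial_tZ\ge\mathcal M^-Z$, and $Z\ge1/2$ on $\mathcal B_r$. Lemma 8 gives $Z(T_1)\ge h:=cr^\gamma/2$ on $\{V\le2C_0\}$. Therefore, on all of $\mathbb R^n$,
$$w(T_1)\le1+\beta V_{T_1}-h+\frac h{2C_0}V.$$

Let $T=T_1+S$, and apply (8) again. For the lower bound, apply (8) to $-w$. We obtain
$$-1-\beta C_0-\beta e^{-\kappa S}V\ \le\ w(T)\ \le\ 1-\frac h2+\beta C_0+\Big(\beta+\frac h{2C_0}\Big)e^{-\kappa S}V.$$
Choose $\beta=h/(8C_0)$, which defines $c_0$. Take $r_0$ small enough that $\beta\le1/2$, and take $S$ with $5e^{-\kappa S}\le1/2$. Then
$$|w(T)+h/4|\le1-C_0\beta+\tfrac12\beta V\le(1-\beta)(1+\beta V).\qquad∎$$

**Proposition 10.** *There is $\vartheta>0$ such that, for any two solutions $u,u'$ of (2) with arbitrary initial data, there is $L\in\mathbb R$ with*
$$|u(t,x)-u'(t,x)-L|\le CV(x)(1+t)^{-\vartheta}.$$
*Moreover, $|u(t,x)-u(t,x_0)|\le CV(x)$ for all $t\ge0$. The constant $C$ depends on the initial data only through their norms $\sup|g|/V$.*

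*Proof.*

**Step 1: a bound uniform in time.** Let $u^0$ be the solution with zero initial datum. Fix $t\ge0$ and $\beta\le1$, and set $A=\max(1,\|u(t)\|_\beta)$. The function $w=u(t+\cdot)-u^0$ is extremal.

By (8), after subtracting a constant, $u(t+\cdot)$ is bounded by $CAV$ on $[0,2]\times\mathbb R^n$, where $C$ is independent of $t$ and $\beta$. Theorem 2, applied to $u(t+\cdot)$ and to $u^0$, gives
$$\operatorname{osc}_{\mathcal B_r}w\le CAr^{\alpha'}$$
for a fixed $\alpha'>0$. Choose $r$ with $Cr^{\alpha'}\le1/2$, and then $\beta=c_0r^\gamma$. Proposition 9 yields
$$\|u(t+T)\|_\beta\le(1-\beta)\max(1,\|u(t)\|_\beta)+\|u^0(T)\|_\beta.$$
Hence $\sup_t\|u(t)\|_\beta<\infty$, which is the second assertion.

**Step 2: the rate.** Let $w=u-u'$. By Step 1 and Theorem 2,
$$\operatorname{osc}_{\mathcal B_r}w(t+\cdot)\le Cr^{\alpha'}\qquad\text{for all }t\ge0.$$
Given a small $\varepsilon>0$, choose $r$ with $Cr^{\alpha'}=\varepsilon/2$, and set $\beta=c_0r^\gamma$. Initially, $\|w(0)\|_\beta\le C/\beta$. As long as $\|w(jT)\|_\beta\ge\varepsilon$, Proposition 9 reduces this quantity by the factor $1-\beta$ at the next step. It therefore falls below $\varepsilon$ at a time
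$$t_\varepsilon\le C\beta^{-1}\log\frac C{\beta\varepsilon}\le C\varepsilon^{-1/\vartheta},$$
for a suitable $\vartheta>0$. By (8), there is a constant $L_\varepsilon$ with $|w(t)-L_\varepsilon|\le C\varepsilon V$ for all $t\ge t_\varepsilon$. Thus $L_\varepsilon$ converges to some $L$, with $|L_\varepsilon-L|\le C\varepsilon$, and the estimate follows. ∎

### 4.2. Existence and uniqueness of the solution

**Theorem 11.** *Under Assumption 7, equation (1) has a solution $(v,\lambda)$ with $v$ continuous and $v/V$ bounded. In this class, $\lambda$ is unique and $v$ is unique up to an additive constant.*

*Proof.* Let $u$ be a solution of (2). By Proposition 10, for each $\tau\ge0$, the difference $u(t+\tau,\cdot)-u(t,\cdot)$ converges to a constant $L(\tau)$ as $t\to\infty$. The function $L$ is additive.

By Proposition 10, (8) and Theorem 2, there is a sequence $t_j\to\infty$ such that $u(t_j+\cdot,\cdot)-u(t_j,x_0)$ converges locally uniformly to a solution $U$. It satisfies $U(t,x)=U(0,x)+L(t)$. Hence $L$ is continuous, and so $L(t)=\lambda t$ for some $\lambda$. The function $v=U(0,\cdot)$ solves (1), and $|v|\le CV$.

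If $(v',\lambda')$ is another solution, Proposition 10 shows that $v-v'+(\lambda-\lambda')t$ converges to a constant. This proves uniqueness. ∎

## 5. Large time behaviour

Let $(v,\lambda)$ be given by Theorem 11. In the two statements below, $u$ is the solution of (2), $\vartheta$ depends only on the equation, and $C$ depends also on $\sup|g|/V$.

**Theorem 12.** *Under Assumption 7, there are $L\in\mathbb R$ and $C,\vartheta>0$ such that*
$$|u(t,x)-\lambda t-v(x)-L|\le CV(x)(1+t)^{-\vartheta}.$$

*Proof.* Apply Proposition 10 with $u'=v+\lambda t$. ∎

**Theorem 13.** *Suppose in addition that the derivative $D_MF(x,p,M)$ exists and is continuous. Then there are $C,\vartheta>0$ such that*
$$|u(t,x)-\lambda t-v(x)-L|\le CV(x)e^{-\vartheta t}.$$

To prove this, we need a Hölder estimate for $u-v-\lambda t$ that is proportional to its own size. Theorem 2 does not provide one. Proposition 5 will, on a ball where $v$ is sufficiently regular.

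In the next three statements, we work in the lifted space. The function $\bar v$ is a continuous solution of $E[\bar v]=0$ under Assumption 1, and we use Proposition 5 with $\alpha=1/2$.

**Lemma 14 (a flat ball).** *There is $A$ such that, for every $\eta>0$, there is a smooth function $\varphi$ with the following property. There are balls $B(y_0,r)$, with $r$ arbitrarily small, on which $|\bar v-\varphi|\le\eta r^2$ and $|J\varphi|\le A$.*

*Proof.*

**Step 1: an extremal test function.** Let $\mathcal Q^\pm$ be the operators $\mathcal P^\pm$ with constants $\nu/2$ and $K+1$. If $\varphi$ touches $\bar v$ from above at $x$, then $E[\varphi](x)\ge0$, and therefore
$$\mathcal Q^+[\varphi](x)\ge\tfrac\nu2|\nabla^2\varphi(x)|+|\nabla\varphi(x)|-C.$$
So the infimum $q$ of $\mathcal Q^+[\varphi](x)$, over all such pairs $(\varphi,x)$ with $x$ in a fixed ball, is finite. Given $\varepsilon\in(0,1)$, choose a pair with $\mathcal Q^+[\varphi](x)<q+\varepsilon$. Near $x$ we have $|J\varphi|\le A$, with $A$ independent of $\varepsilon$.

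Set $W=\varphi-\bar v$. Near $x$ we have $W\ge0$, and $W(x)=0$. By the definition of $q$, we have $\mathcal Q^+[\bar v]\ge q$. Since $\mathcal Q^+$ is subadditive, it follows that
$$\mathcal Q^-[W]\le\varepsilon\quad\text{near }x.$$
By (4), $-W$ also satisfies (6) near $x$, with $F_0(M)=F(x,0,M)-F(x,0,0)$ and with $k$ independent of $\varepsilon$. It is locally Hölder by Theorem 2.

**Step 2: $W$ is small on a ball.** By (L3) and (5), for small $R$ the set $\Theta_{x,R}(Q)$ contains a ball $B(y_0,2r)$ with $r=cR$. Lemma 6, applied with the constants of $\mathcal Q^-$, gives
$$\inf_{B(y,\rho r)}W\le C\rho^{-\gamma}\varepsilon r^2,\qquad y\in B(y_0,2r),\quad0<\rho\le1.$$

Let $h(y)=2-d(y,y_0)/r$, and let $y$ maximise $h^\gamma W$ on the closure of $B(y_0,2r)$. We may assume that the maximum is positive. Set $\rho=h(y)/2$. Then $0\le W\le2^\gamma W(y)$ on $B(y,\rho r)$. For $\tau\le1/2$, Proposition 5 on this ball gives
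$$\begin{aligned}W(y)&\le\inf_{B(y,\tau\rho r)}W+C\tau^{1/2}\big(W(y)+r^2\big)\\&\le C(\tau\rho)^{-\gamma}\varepsilon r^2+C\tau^{1/2}\big(W(y)+r^2\big).\end{aligned}$$
For small $\tau$, we absorb the term in $W(y)$ and multiply by $h(y)^\gamma$. Since $h\ge1$ on $B(y_0,r)$, we obtain
$$0\le W\le C(\tau^{-\gamma}\varepsilon+\tau^{1/2})r^2\quad\text{on }B(y_0,r).$$
The constants do not depend on $\varepsilon$ or $\tau$. We choose first $\tau$, then $\varepsilon$. ∎

**Lemma 15 (improvement of flatness).** *Suppose that $D_MF$ is continuous. Given $A$, there are $\theta\in(0,1/2)$ and $\eta_0,C>0$ with the following property. Let $\eta\le\eta_0$ and $r\le\eta_0\eta$. Let $\varphi$ be smooth, with $|J\varphi(y)|\le A$ and*
$$|J\varphi-J\varphi(y)|\le\eta_0\eta,\qquad|\bar v-\varphi|\le\eta r^2\quad\text{on }B(y,r).$$
*Then there is a polynomial $P$ of degree at most $2$, with coefficients bounded by $C$, such that*
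$$|\bar v-\varphi-\eta r^2P\circ\Theta_{y,r}^{-1}|\le\tfrac\eta2(\theta r)^2\quad\text{on }B(y,\theta r).$$

*Proof.* The constants $\theta$ and $C$ will be fixed below, independently of any sequence. Suppose that there are counterexamples with $\eta_0\to0$. Set
$$W=(\bar v-\varphi)\circ\Theta_{y,r}/(\eta r^2).$$
Then $|W|\le1$ on a fixed neighbourhood of $0$ in $G$. Testing with large multiples of $\pm|\xi|^2$, and using (4), gives $|E[\varphi](y)|\le C\eta$.

Let $p=\nabla\varphi(y)$, $M_0=\nabla^2\varphi(y)$ and $F_0(M)=F(y,p,M_0+M)-F(y,p,M_0)$. By (4), $\bar v-\varphi$ satisfies (6) with $k\le C\eta$. By Proposition 5, the functions $W$ converge uniformly along a subsequence, on a fixed smaller neighbourhood of $0$.

We may assume that $y$, $p$, $M_0$ and $E[\varphi](y)/\eta$ converge. Then $F_0(\eta M)/\eta\to\operatorname{tr}(aM)$ locally uniformly, for some matrix $a$ with $\nu I\le a\le\nu^{-1}I$. Divide the equation by $\eta$. The errors due to the variation of $x$ and of $J\varphi$ are $O(\eta_0)$. So the limit satisfies
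$$Y_0W+\operatorname{tr}(a\nabla^2_YW)=e,\qquad|W|\le1,$$
where $e$ is a constant with $|e|\le C$.

Viscosity solutions of this linear equation are distributional solutions [Ish95]. By Hörmander's theorem [Hör67], they are smooth and satisfy interior estimates. These estimates are uniform in $a$, since a bounded family of automorphisms of $G$ reduces $a$ to $I$.

Let $P$ consist of the terms of degree at most $2$ in the Taylor expansion of $W$ at $0$. Its coefficients are bounded, and $|W-P|\le C_1\|\xi\|^3$ near $0$. By (L3), we can fix $\theta$ so that this error is at most $\theta^2/4$ on the preimage of $B(y,\theta r)$. Uniform convergence then gives a contradiction. ∎

**Proposition 16 (a regular ball).** *Suppose that $D_MF$ is continuous. There is $A$ such that, for each $\delta>0$, there is a ball $B(y_0,r_1)$ with the following property. For each $y$ in this ball, there is a smooth function $\varphi_y$ near $y$ such that*
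$$\bar v-\varphi_y=o\big(d(y,\cdot)^2\big),\qquad|J\varphi_y(y)|\le A,\qquad|y-y_0|+|J\varphi_y(y)-J\varphi_{y_0}(y_0)|\le\delta.$$

*Proof.* Use Lemma 15 with the bound of Lemma 14 increased by $1$. Fix a small $\eta$. Apply Lemma 14 with $\eta/4$, obtaining $\varphi$ and $B(y_0,2r_1)$, with $r_1$ as small as we wish. For $y\in B(y_0,r_1)$, we have $|\bar v-\varphi|\le\eta r_1^2$ on $B(y,r_1)$.

We apply Lemma 15 repeatedly at $y$, with flatness $2^{-j}\eta$ and radius $\theta^jr_1$ at step $j\ge0$. The successive approximations are $\varphi+P_j\circ\Theta_{y,1}^{-1}$, where $P_0=0$ and the coefficients of $P_{j+1}-P_j$ of degree $i$ are bounded by
$$C2^{-j}\eta(\theta^jr_1)^{2-i}.$$
In particular, the coefficients of $P_j$ are bounded by $C\eta$. So the jets of the approximations are Lipschitz, with a constant depending on $\varphi$ but not on $j$ or $y$. Since $\theta<1/2$, all the hypotheses of Lemma 15 persist if $r_1$ is small enough.

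The polynomials $P_j$ converge to some $P$. Set $\varphi_y=\varphi+P\circ\Theta_{y,1}^{-1}$. Then
$$|\bar v-\varphi_y|\le C2^{-j}\eta(\theta^jr_1)^2\ \text{ on }B(y,\theta^jr_1),\qquad|J\varphi_y(y)-J\varphi(y)|\le C\eta.$$
We conclude by choosing $\eta$, and then $r_1$, small. ∎

*Proof of Theorem 13.* Let $\bar v=v+\lambda t$ and $w=u-\bar v$. We lift near a point of $(0,\infty)\times\mathbb R^n$. In Steps 1 and 2, $X_0$ denotes the lift of $X_0-\partial_t$.

**Step 1: testing up to a small error.** Suppose that $E[u]\ge0$, and that $u\le\varphi+o(d(y,\cdot)^2)$ with $u(y)=\varphi(y)$. We claim that $E[\varphi](y)\ge0$.

Indeed, the function $r^{-2}(u-\varphi)(\Theta_{y,r}(\xi))-|\xi|^4$ has a local maximum at a point $\xi_r$, with $\xi_r\to0$ as $r\to0$. The derivatives of $|\xi|^4$ up to order two vanish at $0$. So the claim follows from the viscosity inequality at $\Theta_{y,r}(\xi_r)$ and from (L2). The same holds for supersolutions.

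**Step 2: an equation for $w$.** Take the ball of Proposition 16, and write $p_y=\nabla\varphi_y(y)$ and $M_y=\nabla^2\varphi_y(y)$. Step 1 gives $E[\varphi_y](y)=0$. If $\chi$ touches $w$ from above at $y$, it also gives $E[\varphi_y+\chi](y)\ge0$. Subtracting, we get at $y$
$$X_0\chi+F(y,p_y+\nabla\chi,M_y+\nabla^2\chi)-F(y,p_y,M_y)\ge0.$$
The reverse inequality holds for test functions from below.

Let $F_y(M)=F(y,p_y,M_y+M)-F(y,p_y,M_y)$. If $\delta$ is small, then
$$|F_y(M)-F_{y_0}(M)|\le\varepsilon_0|M|\qquad\text{for all }M.$$
For $|M|\le1$, this follows from the uniform continuity of $D_MF$ on compact sets. For $|M|\ge1$, it follows from (4) and the Lipschitz bounds in $p$ and $M$.

Thus $w$ satisfies (6) on $B(y_0,r_1)$, with $F_0=F_{y_0}$ and $k=0$. The ball does not depend on $u$, and $w$ is locally Hölder by Theorem 2.

**Step 3: conclusion.** Time translations change $\bar v$ only by constants. So we may assume that $y_0$ projects onto a point $(1,x_0)$, and we use this $x_0$ in Proposition 9. By Proposition 5 and (8), for small $\rho$ and every $\beta\le1$,
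$$\operatorname{osc}_{B(y_0,\rho)}w\le C\rho^{1/2}\|w(0)\|_\beta,$$
with $C$ independent of $u$ and $\beta$. The projection of $B(y_0,\rho)$ is a neighbourhood of $(1,x_0)$. Hence there is a fixed $r$ such that $\operatorname{osc}_{\mathcal B_r}w\le\frac12\|w(0)\|_\beta$.

Take $\beta=c_0r^\gamma$, and apply Proposition 9 to each $u(jT+\cdot)$. We get
$$\|w(jT)\|_\beta\le(1-\beta)^j\|w(0)\|_\beta.$$
By (8), there are constants $L_j$ with $|w(t)-L_j|\le C(1-\beta)^jV$ for $t\ge jT$. The theorem follows. ∎

## 6. Application to ergodic control and games

### 6.1. The value of a game with long horizon

Write
$$X_0+\operatorname{tr}(a_\iota\nabla^2)+b_\iota\cdot\nabla=B_\iota\cdot D+\operatorname{tr}(\sigma_\iota\sigma_\iota^*D^2),\qquad\sigma_\iota=(X_1,\dots,X_m)\,a_\iota^{1/2}.\tag{9}$$
Consider the game with state equation and cost
$$dS_t=B_{\iota_t}(S_t)\,dt+\sqrt2\,\sigma_{\iota_t}(S_t)\,dW_t,\qquad\mathbb E\Big[\int_0^Tf_{\iota_t}(S_t)\,dt+g(S_T)\Big],$$
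where $S_0=x$ and $W$ is a Brownian motion. The first player minimises and the second maximises.

Suppose that the control spaces are compact, that $B,\sigma,f$ are continuous and globally Lipschitz in $x$ uniformly in $\iota$, and that $g$ is Lipschitz. The upper value has linear growth and solves (2), by the BSDE approach of [BL08]. Under Assumption 7 with $V\ge c|x|$, it therefore equals
$$\lambda T+v(x)+L+O\big(V(x)T^{-\vartheta}\big).$$
In particular, the long-run value per unit time exists and does not depend on $x$.

The error is exponentially small when $D_MF$ is continuous. This holds, for instance, in a problem with one controller whose Hamiltonian always has a unique minimiser.

### 6.2. Two examples

**Langevin dynamics with controlled temperature.** On $\mathbb R^{2m}$, with variables $(q,\pi)$, let
$$X_i=\partial_{\pi_i},\qquad X_0=\pi\cdot D_q-(\pi+q+DU(q))\cdot D_\pi,$$
where $U$ is smooth with bounded gradient. Let the coefficients be uniformly Lipschitz, with $a_\iota$ uniformly elliptic and bounded, $b_\iota$ bounded, and $f_\iota$ of uniformly linear growth.

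One bracket with the drift gives the directions $\partial_{q_i}$. Controllability holds because any smooth curve $q(t)$ can be followed. The function $V=1+|q|^2+q\cdot\pi+|\pi|^2$ satisfies $\mathcal M^+V\le-V+C\sqrt V$. So Assumption 7 holds, however widely the players can vary the temperature $a_\iota$.

**The non-degenerate semilinear equation.** The equation of [HL19] is
$$\partial_tu=\tfrac12\operatorname{tr}(\sigma\sigma^*D^2u)+\Xi\cdot Du+h(x,Du).$$
Here $\sigma,\Xi,h$ are Lipschitz, $\sigma$ is invertible, $\Xi(x)\cdot x\le\eta_1-\eta_2|x|^2$ and $|\sigma(x)|_F^2\le r_1+r_2|x|^2$. Take $X_0=0$ and $X_i=\partial_i$. If $K$ is a Lipschitz constant of $h$, then
$$h(x,p)=\inf_{p'}\sup_{|b|\le K}\{h(x,p')+b\cdot(p-p')\}.$$
Assumption 7 holds with $V=(1+|x|^2)^{\mu/2}$ when $\mu\ge2$ and $(\mu-1)r_2<2\eta_2$. Since $F$ is affine in $M$, Theorem 13 recovers the exponential convergence proved in [HL19].

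## A. Appendix about viscosity solutions

We work under Assumption 1. The coefficients $\sigma_\iota$ and $B_\iota$ in (9) are locally bounded and locally Lipschitz, uniformly in $\iota$.

**Lemma 17.** *Let $u$ be upper semicontinuous and $u'$ lower semicontinuous. If $E[u]\ge h$ and $E[u']\le h'$, with $h,h'$ continuous, then $\mathcal M^+(u-u')\ge h-h'$.*

*Proof.* Suppose that $u-u'-\varphi$ has a strict local maximum at $x_0$. Maximise
$$u(x)-u'(y)-\varphi(x)-\frac{|x-y|^2}{2\varepsilon}.$$
The maximum points converge to $(x_0,x_0)$, and $|x-y|^2/\varepsilon\to0$. Apply the theorem of sums, and test its matrix inequality against the columns of $\sigma_\iota(x)$ and $\sigma_\iota(y)$.

For each $\iota$, the affine operator with index $\iota$, evaluated on the jet of $u$ at $x$, exceeds its value on the jet of $u'$ at $y$ by at most
$$\mathcal M^+\varphi(x)+C\big(|x-y|^2/\varepsilon+|x-y|\big).$$
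We take the infimum and supremum, and let $\varepsilon\to0$. ∎

**Lemma 18.** *Let $u$ be a continuous solution of $E[u]=0$ in $\Omega'$, and let $\Omega''\Subset\Omega'$. For every small $\eta>0$, there is a Lipschitz function $w$ with $|w-u|\le\eta$ and $|E[w]|\le1$ in $\Omega''$.*

*Proof.* Choose $\chi\in C_c^\infty(\Omega')$ with $0\le\chi\le1$ and $\chi=1$ on $\Omega''$. Choose a bounded Lipschitz function $\phi$ with $|\phi-u|\le\eta$ on $\operatorname{supp}\chi$. For $\mu>0$, consider the double obstacle problem
$$\max\Big\{w-\phi-\chi,\ \min\big\{w-\phi+\chi,\ \mu(w-\phi)-E[w]\big\}\Big\}=0.$$
The obstacles $\phi-\chi$ and $\phi+\chi$ are a subsolution and a supersolution, and comparison follows from Lemma 17. Perron's method gives a continuous solution $w$ between them. We extend it by $\phi$ outside $\operatorname{supp}\chi$.

**Step 1: $w$ is Lipschitz.** Suppose that $w(x)-w(y)-A|x-y|$ has a positive supremum, where $A>\operatorname{Lip}\phi+\operatorname{Lip}\chi$. It is attained, because $w-\phi$ has compact support. At a maximum point, $w(x)$ is strictly above the lower obstacle and $w(y)$ is strictly below the upper one. So both points lie in $\{\chi>0\}$, and the differential inequalities apply there. The theorem of sums gives
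$$\mu(A-\operatorname{Lip}\phi)|x-y|\le C_1(A+1)|x-y|,$$
where $C_1$ depends only on the coefficients on $\operatorname{supp}\chi$. Fix $\mu=C_1+1$. For large $A$ this is impossible, so $w$ is Lipschitz.

**Step 2: $w$ is close to $u$.** Suppose that the maximum of $w-u$ on $\operatorname{supp}\chi$ exceeds $\eta$. At a maximum point we have $w>\phi$, and hence $\chi>0$. Nearby, Lemma 17 gives $\mathcal M^+(w-u)\ge\mu(w-\phi)>0$. Testing with a constant gives a contradiction. The lower bound is symmetric.

Thus $|w-u|\le\eta$ and $|w-\phi|\le2\eta$ on $\operatorname{supp}\chi$. For small $\eta$, the obstacles are not touched in $\Omega''$, and there $|E[w]|\le2\mu\eta\le1$. ∎

**Lemma 19.** *Suppose that $u$ is a subsolution or a supersolution for a continuous operator which depends on $(x,Ju)$ and is nondecreasing in $\nabla^2u$. Then $\widetilde u(x,z)=u(x)$ satisfies the same inequality for the lifted fields.*

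*Proof.* Let $\varphi$ touch $\widetilde u$ from above at $(x,z)$. Then $\varphi(x,\cdot)$ has a local minimum at $z$. For $\varepsilon>0$, the function
$$\widehat\varphi(x')=\min_{z'\text{ near }z}\{\varphi(x',z')+\varepsilon|z'-z|^2\}$$
is smooth near $x$ and touches $u$ from above at $x$. Moreover, $\varphi(x',z')+\varepsilon|z'-z|^2-\widehat\varphi(x')$ has a local minimum at $(x,z)$. At that point, the first derivatives of $\varphi$ and $\widehat\varphi$ along the lifted fields therefore agree, and $\nabla^2\widehat\varphi\le\nabla^2\varphi+C\varepsilon I$. We use the inequality for $\widehat\varphi$ and let $\varepsilon\to0$. Supersolutions are treated in the same way. ∎
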